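\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{Def}[thm]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MWM}{\mathrm{MWM}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Removing Weights and Odd Cycles from Dynamic Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic matching algorithms are often designed for unweighted graphs first, and sometimes only for bipartite ones. Bernstein, Dudeja and Langley (STOC 2021) showed that on bipartite graphs, weights can be added afterwards at almost no cost in the approximation ratio. On general graphs their reduction loses a factor of $3/2$. A reduction without this loss has since been found for ratios close to $1$. It has been missing for the other ratios, which are the only ones known to be achievable in truly sublinear time.

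\medskip

We give a lossless reduction for every ratio. Any $\alpha$-approximate fully dynamic matching algorithm for \emph{unweighted bipartite} graphs yields an $\alpha(1+\eps)$-approximate algorithm for \emph{weighted general} graphs, with overhead in the update time depending only on $\eps$ and $\alpha$. The reduction is black-box, and it preserves determinism, worst-case bounds and the adversary model. One consequence is a deterministic $(2-\Omega_\delta(1))$-approximate weighted matching algorithm for general graphs with $O(n^{\delta})$ amortized update time, for every $\delta>0$.

\medskip

Following Roghani, Saberi and Wajc, we build a bounded-degree sparsifier from matchings in a few slowly changing bipartite graphs. Our new ingredient is the rule that defines these graphs. It discounts each edge by its backlog in a queue that is served by matchings, and it enforces the odd-set constraints without searching for odd sets.
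\end{abstract}

\section{Introduction}

A dynamic matching algorithm keeps an approximately maximum (weight) matching of a graph whose edges are inserted and deleted one at a time. Much is known about the tradeoff between its approximation ratio and its update time, but the known tradeoffs depend on the kind of graph.

Two features of the input stand in the way: edge weights and odd cycles. Without either, a deterministic algorithm achieves a ratio below $2$ in $O(n^\delta)$ update time for any $\delta>0$ \cite{BHN16,BK21}, and a randomized one achieves ratio $1.777$ in $\tilde O(n^{1/4})$ time \cite{BK22}. With odd cycles, the second ratio becomes $1.880$ \cite{BK22}. With both features, the fastest algorithm with a ratio below $2$ that we are aware of takes $O(m^{1/4})$ time \cite{BDL21}, which is $O(\sqrt n)$ on dense graphs.

It is natural to try to close such gaps once, by a reduction. Stubbs and Vassilevska Williams \cite{SV17} removed weights at the price of a factor of $2$ in the ratio. Bernstein, Dudeja and Langley \cite{BDL21} lowered the price to $1+\eps$ on bipartite graphs. On general graphs their reduction pays $3/2$, the integrality gap of fractional matchings. They avoided this factor for two particular algorithms by analyzing the sparsifiers inside them, and left open whether a universal reduction exists. Bernstein and Chen \cite{BC26} gave one for ratio $1+\eps$. However, no algorithm with that ratio and $O(n^{0.99})$ update time is known on dense graphs, and for the faster algorithms above, a factor of $3/2$ takes the ratio past $2$. The question of a lossless reduction for an arbitrary ratio has remained open.

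\subsection{Results}

We answer this question, and in a stronger form than it was asked: the given algorithm only has to work on bipartite graphs. Below, $T(n,m,\Delta)$ is an update time for graphs with $n$ nodes, at most $m$ edges and maximum degree at most $\Delta$. The \emph{type} of an algorithm specifies two things. The first is whether its time bound is amortized or worst-case. The second is whether it is deterministic, randomized against an adaptive adversary, or randomized against an oblivious one.

\begin{center}
\fbox{\begin{minipage}{0.95\linewidth}
\begin{thm}[Lossless Reduction]\label{thm:main}
Let $\alpha\ge1$ be a constant and let $\eps\in(0,1/2)$. Suppose there is an $\alpha$-approximate dynamic matching algorithm for unweighted bipartite graphs with update time $T(n,m,\Delta)$. Then there is an $\alpha(1+\eps)$-approximate dynamic weighted matching algorithm for general graphs, of the same type, with update time
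\[
\gamma\cdot T(\gamma n,\gamma m,\Delta),\qquad \gamma=(1/\eps)^{O(1/\eps)}.
\]
If all weights lie in $\{1,\dots,W\}$, one can take $\gamma=\poly(W/\eps)$.
\end{thm}
\end{minipage}}
\end{center}

So, up to a $1+\eps$ factor in the ratio and a constant factor in time and instance size, weighted general graphs have the same tradeoff as unweighted bipartite graphs. Table~\ref{table:reductions} lists the earlier reductions. Applying Theorem~\ref{thm:main} to the bipartite algorithms of \cite{BK21,BK22} gives our second result.

\begin{thm}\label{thm:apps}
The following dynamic weighted matching algorithms exist for general graphs.
\begin{enumerate}
\item For every constant $\delta>0$, a deterministic $(2-\Omega_\delta(1))$-approximate algorithm with $O(n^\delta)$ amortized update time.
\item Against an oblivious adversary, a $1.777$-approximate algorithm with $\tilde O(n^{1/4})$ update time, and a $1.635$-approximate algorithm with $\tilde O(n^{1/3})$ update time.
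\end{enumerate}
\end{thm}

To our knowledge, $2+\eps$ was the best weighted ratio at each of these update times. The second item also improves the ratios $1.880$ and $1.643$ that \cite{BK22} obtains for \emph{unweighted} general graphs.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|c|l|}
\hline
Given algorithm & Resulting algorithm & Ratio & Reference\\ \hline\hline
unweighted, general & weighted, general & $\alpha\to 2\alpha(1+\eps)$ & \cite{SV17}\\
unweighted, bipartite & weighted, bipartite & $\alpha\to\alpha(1+\eps)$ & \cite{BDL21}\\
unweighted, general & weighted, general & $\alpha\to\frac32\alpha(1+\eps)$ & \cite{BDL21}\\
unweighted, bipartite & unweighted, general & $\alpha\to\frac32\alpha$ & \cite{RSW22}\\
unweighted, bipartite & weighted, general & near $1\to$ near $1$ & \cite{BC26}\\ \hline
unweighted, bipartite & weighted, general & $\alpha\to\alpha(1+\eps)$ & \textbf{Theorem~\ref{thm:main}}\\ \hline
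\end{tabular}
\caption{Black-box reductions for fully dynamic matching.}\label{table:reductions}
\end{table}

The reduction has two limitations. For arbitrary weights its overhead is exponential in $1/\eps$, as in \cite{BDL21}. It also reads the matching of the given algorithm, so it does not apply to algorithms that only estimate the matching size.

\subsection{Our Approach in a Nutshell}

For this overview, suppose that $G$ is unweighted, with maximum matching $M^*$.

\medskip\noindent\textbf{Warm-up: Where $3/2$ Is Lost.}
Running the bipartite algorithm on the double cover of $G$ gives a half-integral fractional matching of value at least $|M^*|/\alpha$. This solution may consist of disjoint triangles, each of value $3/2$ and each containing a matching of only one edge. We could delete these edges and ask again, but they may be exactly the edges of $M^*$. We could instead restrict the next query to a well-chosen set of nodes, as boosting methods do. But switching a node off costs as many updates as the node has edges. We can only afford auxiliary graphs that are obtained from $G$ by a fixed transformation and a \emph{sparse} set of modifications.

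\medskip\noindent\textbf{Growing a Sparsifier.}
We take our architecture from Roghani, Saberi and Wajc \cite{RSW22}. They start with a bounded-degree subgraph, a kernel, and let it define a constant number of bipartite graphs. A bipartite algorithm is run on each, and the resulting matchings are added to the kernel. The union still has bounded degree, so it can be solved almost optimally, and controlling recourse keeps the whole construction cheap to update. Their bipartite graphs are tailored to the tight cases of kernels, and turn a bipartite ratio of $3/2+\eps$ into a ratio just below $2$. We need bipartite graphs that let all of the given algorithm's ratio through.

\medskip\noindent\textbf{Discounting Known Edges.}
Give each edge found so far a penalty $z_e\in[0,1]$, and query the bipartite algorithm with weights $1-z_e$. The weight that $M^*$ loses in this way sits on edges that we already know. We can therefore recover it ourselves, by computing a matching $M$ of almost maximum $z$-weight. If $y$ is the fractional answer to the query, then
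\[
\textstyle\sum_e(1-z_e)\,y_e+\sum_{e\in M}z_e\ \ge\ |M^*|/\alpha .
\]
This inequality loses nothing beyond $\alpha$, whatever the penalties are. It remains to choose the penalties so that the two terms can be realized by one matching.

\medskip\noindent\textbf{Penalties as Backlogs.}
Think of each edge as a queue. In every round, $y$ adds work to the queues and $M$ serves them, and the penalty of an edge is proportional to its backlog. Backlogs stay bounded, because an edge with penalty $1$ vanishes from the query. Hence, after $\poly(1/\eps)$ rounds, the average of the vectors $y$ exceeds the average of the matchings $M$ by at most $O(\eps^2)$ on each edge. It therefore almost satisfies every odd-set constraint. A quadratic potential shows that this average has value about $|M^*|/\alpha$. Its support is our sparsifier (Section~\ref{sec:static}).

\medskip\noindent\textbf{Dynamizing Our Approach.}
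Each round has its own copy of the bipartite algorithm. Only $O_\eps(|M^*|)$ edges carry penalties, and a matching stays good for $\Theta(\eps|M^*|)$ updates. So we can recompute all penalties once per phase of this length, and pass the differences to the copies as ordinary edge updates (Section~\ref{sec:dynamic}). Section~\ref{sec:together} extends the result from small weights to arbitrary ones.

\subsubsection{Conceptual Contributions}

The first point is that a black box with a poor ratio can still be steered without loss. Whatever weight we remove from its input lies on a sparse graph, where we can optimize almost exactly.

The second is that the integrality gap costs only a bounded number of adaptive rounds, each differing from the input on few edges. This kind of adaptivity is nearly free in the fully dynamic model.

\subsection{Related Work}

\noindent\textbf{Reductions for Weighted Matching.}
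Gupta and Peng \cite{GP13} reduce the range of the weights to a constant depending on $\eps$. The reduction of \cite{BDL21} combines this with the unfolding of Kao, Lam, Sung and Ting \cite{KLST01}. We use both tools. For ratios near $1$, Bernstein et al.\ \cite{BCDLST25} and Chen \cite{Chen26a} obtain much smaller weight ranges, and general graphs are treated in \cite{BC26}; see also \cite{Chen26b}.

\medskip\noindent\textbf{Avoiding the Integrality Gap.}
Fractional matchings with small values on all edges have almost no integrality gap. Versions of this fact underlie the analysis of kernels \cite{BHI18,ACCSW18,Waj20,RSW22} and the decremental algorithm of \cite{ABD22}. Those works control the fractional matching they round, whereas ours comes from an arbitrary algorithm.

\medskip\noindent\textbf{Penalties and Queues.}
Moving hard constraints into the objective and calling an oracle repeatedly is a classical method \cite{PST95}, which Ahn and Guha \cite{AG14} applied to odd sets. Serving queues by maximum weight matchings, with a quadratic potential for the analysis, goes back to Tassiulas and Ephremides \cite{TE92}. Our calculation follows the drift-plus-penalty pattern of \cite{Nee10}. What we add is the use of this rule to obtain a lossless reduction whose queries can be maintained dynamically.

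\section{Preliminaries}\label{sec:prelims}

\textbf{Problem statement.}
The input is a simple graph $G=(V,E)$ on $n$ fixed nodes. It starts empty and undergoes edge insertions and deletions. Each edge has a positive integer weight $w(e)$ that fits in a machine word. We write $\mu(G)$ for the maximum size of a matching, $\MWM(c)$ for the maximum weight of a matching under weights $c$, and $\OPT=\MWM(w)$. For functions $f,g$ on $E$ we write $f(M)=\sum_{e\in M}f(e)$ and $\ip{f}{g}=\sum_e f(e)g(e)$, and $fg$ is the pointwise product. We let $[C]=\{1,\dots,C\}$.

An algorithm is \emph{$\alpha$-approximate} if after every update it holds a matching $M$ with $w(M)\ge\OPT/\alpha$. It must be able to report $|M|$ in $O(1)$ time and to list $M$ in $O(|M|+1)$ time. Guarantees of randomized algorithms hold with high probability throughout polynomially many updates. We assume that $T\ge1$ is nondecreasing, and we let constants depend on $\alpha$. We work in the word RAM, with $O(1)$-time access to an edge from its endpoints.

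\medskip\noindent\textbf{Matching Theory Basics.}
We use the following two results.

\begin{prop}[Edmonds \cite{Edm65}]\label{prop:edmonds}
A vector $x\in\mathbb R^E_{\ge0}$ is a convex combination of matchings if and only if $\sum_{e\ni v}x(e)\le1$ for every node $v$, and $x(E[S])\le(|S|-1)/2$ for every node set $S$ of odd size.
\end{prop}

\begin{prop}[Duan and Pettie \cite{DP14}]\label{prop:dp}
For $k\ge2$, a $(1+1/k)$-approximate maximum weight matching of a graph with $m$ edges can be computed deterministically in $O(mk\log k)$ time.
\end{prop}

A \emph{double matching} is a function $X:E\to\{0,1,2\}$ with $\sum_{e\ni v}X(e)\le2$ for all $v$. The endpoints of a maximum matching cover all edges, so the support of a double matching has at most $4\mu(G)$ edges.

\subsection{Dynamic Matching Background}

The two propositions below are variants of known results. We prove them in Appendix~\ref{app:prelims}.

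\medskip\noindent\textbf{Unfolding.}
The next construction applies the unfolding of \cite{KLST01} to the double cover of $G$.

\begin{Def}
Let $c:E\to\{0,\dots,C\}$. The unweighted bipartite graph $B(c)$ has nodes $v^L_i$ and $v^R_i$ for all $v\in V$ and $i\in[C]$. For every ordered pair $(u,v)$ with $uv\in E$, and every $i\in[c(uv)]$, it has the edge $u^L_i\,v^R_{c(uv)+1-i}$.
\end{Def}

This graph has $2Cn$ nodes and at most $2C|E|$ edges, and its maximum degree is at most that of $G$. Inserting, deleting or reweighting one edge of $G$ causes at most $4C$ updates to it.

\begin{prop}[Unfolding]\label{prop:unfold}
We have $2\,\MWM(c)\le\mu(B(c))\le4C\mu(G)$. Given a matching $N$ of $B(c)$, one can compute deterministically in $O(|N|k\log k)$ time a double matching $X$, supported on edges with $c(e)>0$, such that $\ip cX\ge|N|/(1+1/k)$.
\end{prop}

\noindent\textbf{Bounding Recourse.}
We replace one matching by another gradually, in the manner of Solomon and Solomon \cite{SS21}.

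\begin{prop}[Gradual Replacement]\label{prop:gradual}
Let $M$ and $M'$ be matchings in a multigraph with weights in $[W]$. In $O(|M|+|M'|)$ time one can compute a sequence of edge removals and additions that turns $M$ into $M'$. Every intermediate set is a matching contained in $M\cup M'$, of weight at least $\min\{w(M),w(M')\}-2W$.
\end{prop}

\section{Building a Sparsifier from Bipartite Matchings}\label{sec:static}

In this section $G$ is a fixed graph with weights in $[W]$, and $M^*$ is a maximum weight matching. Section~\ref{sec:alg} describes a procedure that asks for $\alpha$-approximate matchings in a few bipartite graphs. Section~\ref{sec:weight} shows that the average of the answers has large weight. Section~\ref{sec:odd} shows that this average is almost a convex combination of matchings of $G$.

\medskip\noindent\textbf{Notation and parameters.}
We fix an integer $k\ge36$, and set $r=k^3$ and $\beta=\alpha(1+1/k)$. All graphs $B(c_t)$ below use $C=kW$.

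\subsection{The Backlog Algorithm}\label{sec:alg}

Algorithm~\ref{alg:backlog} keeps an integer backlog $q_t(e)$ for every edge. Lines~\ref{line:serve} and~\ref{line:out} use Proposition~\ref{prop:dp}.

\begin{algorithm}[h]
\caption{\textsc{backlog}$(G,w)$}\label{alg:backlog}
\begin{algorithmic}[1]
\State $q_1(e)\gets0$ for all $e\in E$
\For{$t=1,\dots,r$}
\State $c_t(e)\gets w(e)\cdot\max\{k-q_t(e),0\}$ for all $e\in E$
\State $N_t\gets$ any $\alpha$-approximate matching of $B(c_t)$\label{line:query}
\State $X_t\gets$ the double matching obtained from $N_t$ by Proposition~\ref{prop:unfold}
\State $M_t\gets$ a $(1+1/k)$-approximate matching of $\{e:q_t(e)>0\}$ under weights $wq_t$\label{line:serve}
\State $q_{t+1}(e)\gets\max\{q_t(e)-2\cdot\one_{M_t}(e),\,0\}+X_t(e)$ for all $e\in E$\label{line:update}
\EndFor
\State $H\gets$ the union of the supports of $X_1,\dots,X_r$
\State \Return a $(1+1/k)$-approximate matching of $H$ under weights $w$\label{line:out}
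\end{algorithmic}
\end{algorithm}

\begin{obs}\label{obs:sparse}
The graph $H$ has maximum degree at most $2r$ and at most $4r\mu(G)$ edges. Every $q_t$ is supported on $H$. In particular, $c_t(e)=kw(e)$ for all $e\notin H$.
\end{obs}

The next observation says that the work arriving at an edge is nearly balanced by the service it receives.

\begin{obs}\label{obs:balance}
Every edge $e$ satisfies
\[
\sum_{t=1}^r\one_{M_t}(e)\ \le\ \sum_{t=1}^rX_t(e)\ \le\ 2\sum_{t=1}^r\one_{M_t}(e)+k+1 .
\]
\end{obs}
\begin{proof}
If $q_t(e)\ge k$, then $c_t(e)=0$, so $X_t(e)=0$ and the backlog does not grow. Otherwise $q_{t+1}(e)\le(k-1)+2$. Hence $0\le q_t(e)\le k+1$ for all $t$.

Let $d_t=\min\{q_t(e),2\cdot\one_{M_t}(e)\}$. By Line~\ref{line:update}, $q_{r+1}(e)=\sum_tX_t(e)-\sum_td_t$. Edges of $M_t$ have backlog at least $1$, so $\one_{M_t}(e)\le d_t\le2\cdot\one_{M_t}(e)$. The two claimed inequalities now follow from $q_{r+1}(e)\ge0$ and $q_{r+1}(e)\le k+1$.
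\end{proof}

We analyze $H$ through the vector
\[
x:=\frac1{2r}\sum_{t=1}^rX_t .
\]
It is supported on $H$ and satisfies $\sum_{e\ni v}x(e)\le1$ for every node $v$.

\subsection{Discounting loses no weight}\label{sec:weight}

We first consider a single round.

\begin{lem}\label{lem:round}
For every $t\in[r]$,
\[
k\ip w{X_t}\ \ge\ \frac{2k\,\OPT}{\beta}+\ip{wq_t}{X_t-2\cdot\one_{M_t}}.
\]
\end{lem}
\begin{proof}
By Proposition~\ref{prop:unfold} and the choice of $N_t$,
\[
\ip{c_t}{X_t}\ge\frac{\mu(B(c_t))}{\alpha(1+1/k)}\ge\frac{2\,c_t(M^*)}{\beta}.
\]
By Line~\ref{line:serve} and $\beta\ge1+1/k$,
\[
2\ip{wq_t}{\one_{M_t}}\ge\frac{2\,(wq_t)(M^*)}{\beta}.
\]
Every edge has $c_t(e)+w(e)q_t(e)\ge kw(e)$. Adding the two bounds therefore gives
\[
\ip{c_t}{X_t}+2\ip{wq_t}{\one_{M_t}}\ge 2k\,\OPT/\beta .
\]
On the support of $X_t$ we have $q_t<k$, so $\ip{c_t}{X_t}=k\ip w{X_t}-\ip{wq_t}{X_t}$. Substituting and rearranging proves the lemma.
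\end{proof}

The last term of Lemma~\ref{lem:round} can be very negative in one round. Summed over all rounds, it is essentially half the growth of the potential $\sum_e w(e)q_t(e)^2$, which starts at zero and stays nonnegative.

\begin{lem}\label{lem:drift}
We have $\sum_{t=1}^r\ip{wq_t}{X_t-2\cdot\one_{M_t}}\ge-3\sum_{t=1}^r\ip w{X_t}$.
\end{lem}
\begin{proof}
For $q\ge0$, $a\in\{0,2\}$ and $X\in\{0,1,2\}$,
\[
\big(\max\{q-a,0\}+X\big)^2\le(q-a)^2+2qX+X^2\le q^2+2q(X-a)+2a+2X .
\]
Apply this to Line~\ref{line:update} with $a=2\cdot\one_{M_t}(e)$. Multiply by $w(e)$ and sum over all edges and rounds. Since $q_1=0$, the squares telescope to
\[
0\le\sum_ew(e)q_{r+1}(e)^2\le2\sum_t\ip{wq_t}{X_t-2\cdot\one_{M_t}}+4\sum_tw(M_t)+2\sum_t\ip w{X_t}.
\]
The first inequality of Observation~\ref{obs:balance} gives $\sum_tw(M_t)\le\sum_t\ip w{X_t}$, and the claim follows.
\end{proof}

\begin{lem}\label{lem:weight}
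We have $\ip wx\ge\OPT/(\beta(1+3/k))$.
\end{lem}
\begin{proof}
Summing Lemma~\ref{lem:round} over all rounds and applying Lemma~\ref{lem:drift} yields
\[
(k+3)\sum_t\ip w{X_t}\ge2kr\,\OPT/\beta .
\]
Divide by $2r(k+3)$.
\end{proof}

\subsection{Bounded backlogs control odd sets}\label{sec:odd}

\begin{lem}\label{lem:odd}
The vector $x/(1+1/k)$ is a convex combination of matchings of $H$.
\end{lem}
\begin{proof}
Let $\bar M=\frac1r\sum_t\one_{M_t}$. By the second inequality of Observation~\ref{obs:balance}, every edge satisfies
\[
x(e)\le\bar M(e)+\frac{k+1}{2r}\le\bar M(e)+\frac1{k^2}.
\]
We check the conditions of Proposition~\ref{prop:edmonds}. The degree constraints already hold for $x$. Let $S$ be a node set of odd size $s\ge3$.

Suppose that $s\le k$. As $\bar M$ is an average of matchings, $\bar M(E[S])\le(s-1)/2$. As $G$ is simple, $E[S]$ has at most $s(s-1)/2$ edges. Hence
\[
x(E[S])\le\frac{s-1}2+\frac{s(s-1)}{2k^2}\le\Big(1+\frac1k\Big)\frac{s-1}2 .
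\]
Suppose instead that $s\ge k+1$. Then the degree constraints suffice:
\[
x(E[S])\le\frac s2=\Big(1+\frac1{s-1}\Big)\frac{s-1}2\le\Big(1+\frac1k\Big)\frac{s-1}2 .
\]
So $x/(1+1/k)$ is a convex combination of matchings. These lie in $H$, since $x$ is supported on $H$.
\end{proof}

We can now state the guarantee of the static procedure.

\begin{thm}\label{thm:static}
However the matchings in Line~\ref{line:query} are chosen, Algorithm~\ref{alg:backlog} returns an $\alpha(1+7/k)$-approximate maximum weight matching of $G$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:odd}, $H$ contains a matching of weight at least $\ip wx/(1+1/k)$. Line~\ref{line:out} loses another factor of $1+1/k$. By Lemma~\ref{lem:weight} and $k\ge36$, the ratio is at most
\[
\alpha(1+1/k)^3(1+3/k)\le\alpha e^{6/k}\le\alpha(1+7/k).\qedhere
\]
\end{proof}

\section{Sparsifier Maintenance}\label{sec:dynamic}

We now implement Algorithm~\ref{alg:backlog} under updates, still with weights in $[W]$. Let $\calA$ be the given bipartite algorithm. Let $G_\tau$ be the graph after update $\tau$, with maximum matching size $\mu_\tau$ and optimal weight $\OPT_\tau$. One update changes these two quantities by at most $1$ and $W$, respectively. We write $\rho=\alpha(1+7/k)$ and assume that $k\ge\max\{36,24\alpha\}$, so that $6\rho/k\le1/2$. An edge that is deleted and later inserted again is treated as a new edge.

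\subsection{The Basic Maintenance Algorithm}

We use independent copies $\calA_0,\calA_1,\dots,\calA_r$ of $\calA$.

\medskip\noindent\textbf{Phases.}
Copy $\calA_0$ runs in real time on $B(\one)$, where $\one$ gives every edge weight $1$ and $C=1$. By Proposition~\ref{prop:unfold}, the size $\nu$ of its matching after update $\tau$ satisfies $2\mu_\tau/\alpha\le\nu\le4\mu_\tau$.

As in \cite{GP13}, we divide the updates into phases. If a phase begins with update $\tau$, we pass this update to $\calA_0$, read $\nu$, and set
\[
\ell=\max\Big\{1,\Big\lfloor\frac{\nu}{4kW}\Big\rfloor\Big\}.
\]
The phase consists of updates $\tau,\dots,\tau+\ell-1$. We write $\tau'$ and $\ell'=\tau-\tau'$ for the start and the length of the previous phase. For the first phase, $\tau'=0$ and $\ell'=1$.

\begin{obs}\label{obs:phase}
The quantities $\mu_\tau$ and $\mu_{\tau'}$ are $O(kW\ell)$, and $\ell'=O(\ell)$. If $\ell\ge2$, then $\ell\le\mu_\tau/(kW)$ and $\ell'\le2\mu_\tau/(kW)$.
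\end{obs}
\begin{proof}
We have $\nu<4kW(\ell+1)\le8kW\ell$, so $\mu_\tau\le4\alpha kW\ell$. If $\ell\ge2$, then $\ell\le\nu/(4kW)\le\mu_\tau/(kW)$.

If $\ell'\ge2$, the same bound for the previous phase gives $kW\ell'\le\mu_{\tau'}\le\mu_\tau+\ell'$. Hence $\ell'\le2\mu_\tau/(kW)\le8\alpha\ell$. If $\ell'=1$, then $\ell'\le\ell$. Both claims about $\ell'$ follow. Finally, $\mu_{\tau'}\le\mu_\tau+\ell'$.
\end{proof}

\noindent\textbf{The job of a phase.}
During the phase we run Algorithm~\ref{alg:backlog} on the snapshot $G_\tau$, starting from $q_1=0$. The job keeps a private copy of the graph, which it advances from $G_{\tau'}$ to $G_\tau$. Updates after $\tau$ are buffered for the next job. The backlogs are stored by their supports, and $c_t$ is never written out in full.

The query of round $t$ is answered by $\calA_t$. This copy still holds the graph $B(c_t)$ from round $t$ of the previous phase. The new graph can differ from it only at edges of $G$ that
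\begin{enumerate}
\item were inserted or deleted by one of the updates $\tau'+1,\dots,\tau$, or
\item lie in the support of the old or the new $q_t$.
\end{enumerate}
We first delete the old images of all these edges from $\calA_t$, and then insert their new images. We read the matching of $\calA_t$ and use it as $N_t$. The copy receives no other updates in this phase.

\medskip\noindent\textbf{The output.}
Let $M$ be the matching computed by the previous job, empty at first, and let $M'$ be the one computed by the current job. We keep a \emph{nominal} matching, which equals $M$ when the phase begins. The job ends by turning it into $M'$, using Proposition~\ref{prop:gradual}.

The output consists of the nominal edges that have not been deleted from $G$. To maintain it, we flag each edge when it is deleted, remove it from the output if it is there, and never add a flagged edge.

\medskip\noindent\textbf{Scheduling.}
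A \emph{step} is either one update to a copy of $\calA$ or $O(1)$ other operations. The next lemma bounds the number of steps in a job by $P\ell$, where $P=O(k^9W^2)$. After each update of the phase, we perform the next $P$ steps of the job.

\begin{lem}\label{lem:work}
The job of a phase takes $O(k^9W^2\ell)$ steps. Every copy of $\calA$ always holds a bipartite graph with at most $2kWn$ nodes, at most $2kWm$ edges, and maximum degree at most $\Delta$.
\end{lem}
\begin{proof}
By Observations~\ref{obs:sparse} and~\ref{obs:phase}, the number of edges of $G$ whose images are replaced in one round is at most
\[
\ell'+4r\mu_{\tau'}+4r\mu_\tau=O(k^4W\ell).
\]
Each causes at most $4kW$ updates to $\calA_t$, for a total of $O(k^5W^2\ell)$.

By Proposition~\ref{prop:unfold}, $|N_t|\le4kW\mu_\tau$. So reading $N_t$ and computing $X_t$ takes $O(k^4W^2\ell)$ steps. Computing $M_t$ and $q_{t+1}$ involves $O(k^4W\ell)$ edges, and takes $O(k^6W\ell)$ steps by Proposition~\ref{prop:dp}. There are $k^3$ rounds. Advancing the snapshot, Line~\ref{line:out} and the gradual replacement each cost no more than the bound for one round.

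Deletions precede insertions, so the graph of $\calA_t$ is always a subgraph of its old or its new instance. This gives the second claim.
\end{proof}

\begin{lem}\label{lem:approx}
After every update, the output is an $\alpha(1+O(1/k))$-approximate matching of the current graph.
\end{lem}
\begin{proof}
The output is always a matching of the current graph. If $\ell=1$, the job finishes within update $\tau$. The output is then $M'$, which is $\rho$-approximate for $G_\tau$ by Theorem~\ref{thm:static}.

Suppose that $\ell\ge2$, and put $\lambda=\OPT_\tau/k\ge\mu_\tau/k$. By Observation~\ref{obs:phase}, $2W\le W\ell\le\lambda$ and $W\ell'\le2\lambda$. Theorem~\ref{thm:static} gives
\[
w(M')\ge\OPT_\tau/\rho,\qquad w(M)\ge\OPT_{\tau'}/\rho\ge\OPT_\tau/\rho-2\lambda .
\]
By Proposition~\ref{prop:gradual}, the nominal matching always weighs at least $\OPT_\tau/\rho-3\lambda$. Each of its edges was present in $G_{\tau'}$ or in $G_\tau$. So at most $\ell'+\ell$ of them have been deleted, with total weight at most $3\lambda$. The output therefore weighs at least $\OPT_\tau/\rho-6\lambda$.

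The current optimum is at most $\OPT_\tau+W\ell\le(1+1/k)\OPT_\tau$. Hence the ratio is at most
\[
\frac{\rho\,(1+1/k)}{1-6\rho/k}=\alpha(1+O(1/k)).\qedhere
\]
\end{proof}

It remains to check that each copy of $\calA$ is used within its guarantees. This needs some care for oblivious adversaries, because the inputs of the copies depend on outputs of other copies.

\begin{lem}\label{lem:type}
The algorithm has the same type as $\calA$, and its update time is $O(P)\cdot T(2kWn,2kWm,\Delta)$.
\end{lem}
\begin{proof}
Each update to $G$ causes $O(P)$ steps. If the bound $T$ is worst-case, this proves the time bound directly. If it is amortized, then the first $u$ updates to $G$ cause $O(Pu)$ updates to the copies in total. Every copy starts from the empty graph, so the bound holds in the amortized sense.

All parts of the algorithm other than the copies are deterministic. If $\calA$ tolerates an adaptive adversary, we regard the real adversary and the rest of our algorithm together as the adversary of each copy.

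Suppose that $\calA$ only tolerates an oblivious adversary, and fix the updates to $G$. To make the process well defined even if some copy errs, let a job that is unfinished at the end of its phase be completed at once. The input of $\calA_0$ is fixed, and its coins determine the phases. The backlogs restart from zero in every phase. So in every phase, $q_t$ depends only on the snapshot and on the answers of $\calA_1,\dots,\calA_{t-1}$. By induction on $t$, the entire sequence of updates and reads applied to $\calA_t$ is determined by the coins of $\calA_0,\dots,\calA_{t-1}$. It is therefore independent of the coins of $\calA_t$.

In both randomized cases, a union bound over the $r+1$ copies completes the proof.
\end{proof}

\subsection{Application: Small Weights}

Take $k=\Theta(1/\eps)$ large enough in Lemmas~\ref{lem:work}--\ref{lem:type}. Each step changes the output by $O(1)$ edges, so we obtain the following. The case $W=1$ is a lossless reduction for unweighted general graphs with $\poly(1/\eps)$ overhead.

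\begin{thm}\label{thm:small}
Under the hypothesis of Theorem~\ref{thm:main}, there is an $\alpha(1+\eps)$-approximate algorithm of the same type for general graphs with weights in $[W]$. Its update time is $\gamma\cdot T(\gamma n,\gamma m,\Delta)$, where $\gamma=\poly(W/\eps)$, and its output changes by at most $\gamma$ edges per update.
\end{thm}

\section{Putting it all Together: Arbitrary Weights}\label{sec:together}

To finish, we use the weight bucketing of Gupta and Peng \cite{GP13}. We give the argument in full, since we need it for an arbitrary ratio.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The claim for weights in $[W]$ is Theorem~\ref{thm:small}. For arbitrary weights, let $h=\Theta(1/\eps)$ be a sufficiently large power of two. The \emph{class} of an edge $e$ is $\lfloor\log_hw(e)\rfloor$.

For a shift $s\in\{0,\dots,h-1\}$ and an integer $b\ge-1$, put $a=s+bh+1$. \emph{Block} $(s,b)$ consists of the edges in classes $a,\dots,a+h-2$. The blocks of shift $s$ partition the edges whose class is not congruent to $s$ modulo $h$.

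In block $(s,b)$ we use the weights $\hat w(e)=\lfloor w(e)/h^{a-1}\rfloor$. They lie in $[h,h^h)$ and satisfy
\[
h^{a-1}\hat w(e)\le w(e)\le(1+1/h)\,h^{a-1}\hat w(e).
\]
We run Theorem~\ref{thm:small} on each block, with $W=h^h$ and accuracy $1/h$. This maintains a matching $M_{s,b}$ that is $\alpha(1+1/h)^2$-approximate for its block under $w$.

Let $M_s$ consist of each edge of each $M_{s,b}$ that shares no endpoint with an edge of any $M_{s,b'}$ with $b'>b$. This is a matching. We store all $h$ matchings $M_s$, and output the heaviest by keeping a pointer to it.

\medskip\noindent\textbf{Approximation Ratio.}
Fix $s$ and an edge $f\in M_{s,b'}$. For $i\ge1$, the edge $f$ meets at most two edges of $M_{s,b'-i}$, and each of them weighs less than $w(f)\,h^{-1-(i-1)h}$. So the edges that $f$ excludes from $M_s$ have total weight at most $4w(f)/h$. Hence
\[
w(M_s)\ge(1-4/h)\sum_bw(M_{s,b}).
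\]
Every edge of a maximum weight matching $M^*$ is omitted by exactly one shift. So for some $s$, the blocks of shift $s$ contain a part of $M^*$ of weight at least $(1-1/h)\OPT$. For this shift,
\[
w(M_s)\ge\frac{(1-4/h)(1-1/h)}{\alpha(1+1/h)^2}\cdot\OPT\ge\frac{\OPT}{\alpha(1+\eps)}.
\]

\noindent\textbf{Running Time.}
An update affects at most one block per shift. By Theorem~\ref{thm:small}, these blocks take total time $\gamma\cdot T(\gamma n,\gamma m,\Delta)$ with $\gamma=h^{O(h)}$, and their matchings change by at most $\gamma$ edges.

For every shift and node, we store the incident edge of each $M_{s,b}$ and a bit mask of the blocks in which the node is matched. Weights fit in a word, so the mask takes $O(1)$ words and the highest such block is found in $O(1)$ time. An edge is in $M_s$ exactly when it is the highest at both of its endpoints. One change to some $M_{s,b}$ alters the highest edge of at most two nodes. So $M_s$ and its weight are updated in $O(1)$ time per change.

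Each block receives a subsequence of the input that is selected by weight alone, so the type is preserved.
\end{proof}

If all weights are at most $R$, the algorithm stores $O_\eps(1+\log R)$ copies of $\calA$. We conclude with the concrete tradeoffs.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
Bhattacharya and Kiss \cite{BK21}, rounding the fractional algorithm of \cite{BHN16}, prove the following. For every $\delta>0$ there are $c>0$ and a deterministic $(2-c)$-approximate algorithm for unweighted bipartite graphs with $O(n^\delta)$ amortized update time. Theorem~\ref{thm:main} with $\eps=c/4$ gives ratio $(2-c)(1+c/4)\le2-c/2$.

Behnezhad and Khanna \cite{BK22} give randomized algorithms for unweighted bipartite graphs against an oblivious adversary. They maintain at least a $0.563$ fraction of the optimum in $\tilde O(n^{1/4})$ update time, and at least a $0.612$ fraction in $\tilde O(n^{1/3})$ update time. Since $1/0.563<1.7763$ and $1/0.612<1.634$, Theorem~\ref{thm:main} with $\eps=10^{-4}$ gives the second item.
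\end{proof}

\appendix
\section{Omitted Proofs of Section~\ref{sec:prelims}}\label{app:prelims}

\begin{proof}[Proof of Proposition~\ref{prop:unfold}]
The images of the edges of a matching $M$ of $G$ form a matching of size $2c(M)$ in $B(c)$. This gives the lower bound. The graph $G$ has a vertex cover of size $2\mu(G)$, and the $2C$ copies of each of its nodes together cover $B(c)$. This gives the upper bound.

Given $N$, let $D$ be the bipartite graph that has an edge $u^Lv^R$ of weight $c(uv)$ whenever $N$ contains an edge $u^L_iv^R_j$. It has at most $|N|$ edges, all of positive weight. By Egerv\'ary's theorem, there are nonnegative integers $y(\cdot)$ on the nodes of $D$ such that $y(u^L)+y(v^R)\ge c(uv)$ on every edge, and whose sum is the maximum weight of a matching in $D$.

Consider the nodes $u^L_i$ with $i\le y(u^L)$ and the nodes $v^R_j$ with $j\le y(v^R)$. They cover $N$, since an uncovered edge $u^L_iv^R_j$ would satisfy
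\[
c(uv)+1=i+j\ge y(u^L)+y(v^R)+2\ge c(uv)+2 .
\]
So $D$ has a matching of weight at least $|N|$.

Compute a $(1+1/k)$-approximate matching of $D$ by Proposition~\ref{prop:dp}. Let $X(uv)$ be the number of the edges $u^Lv^R$ and $v^Lu^R$ that it contains. Then $X$ is a double matching with the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gradual}]
Each component of the symmetric difference of $M$ and $M'$ is an alternating path or an even cycle. Write it as a cyclic sequence $o_1,f_1,\dots,o_p,f_p$ with $o_i\in M$ and $f_i\in M'$, padding the ends of a path with dummy edges of weight zero. We can do this so that $f_i$ meets no edge of $M$ other than $o_i$ and $o_{i+1}$, with indices taken modulo $p$.

Let $g_i=w(f_i)-w(o_i)$ and $g=\sum_ig_i$. Rotate the sequence so that it starts just after an index with minimum prefix sum of the $g_i$. Every prefix sum of the rotated sequence is then at least $\min\{0,g\}$.

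To process the component, first remove $o_1$. Then, for $i=1,\dots,p$, remove $o_{i+1}$ if $i<p$, and add $f_i$. Every intermediate set is a matching. Its weight is at least the weight before the component, plus a prefix sum, minus $2W$.

We process the components with $g\ge0$ first. Each of them begins at weight at least $w(M)$, so the weight stays at least $w(M)-2W$. Each remaining component ends at weight at least $w(M')$, so while it is processed the weight stays at least $w(M')-2W$.
\end{proof}

\end{document}
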